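\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\price}{\mathrm{price}}
\newcommand{\Vt}{\Lambda_{\mathrm{tree}}}
\newcommand{\Vs}{\Lambda_{\mathrm{settle}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Base}{\textsc{Base}}

\title{1.97-Approximation for Prize-Collecting Steiner Forest\\
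and 1.721-Approximation for Steiner Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best approximation factor known for the prize-collecting Steiner forest problem (PCSF) is $2$, due to Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi. We give a randomized polynomial-time $1.97$-approximation. Its main subroutine is a $1.721$-approximation for Steiner forest, which improves the factor $1.994$ of Gupta and Traub. The subroutine handles one range of distances at a time and chooses at random between growing moats and buying optimal solutions of small subproblems. To handle penalties, we run it inside a gradient method that estimates which demands an optimal solution leaves unconnected.
\end{abstract}

\section{Introduction}

An instance of the Steiner forest problem consists of an undirected graph $G=(V,E)$, edge costs $c:E\to\mathbb{Q}_{\ge0}$, and a set $D$ of vertex pairs. The task is to connect every pair at minimum cost. In the prize-collecting Steiner forest problem (PCSF), each pair $i\in D$ also has a penalty $\pi_i\ge0$, which may be paid instead of connecting it. A solution is thus a forest $F$ and a set $Q\subseteq D$ such that $F$ connects all pairs outside $Q$. Its cost is $c(F)+\pi(Q)$, and $\OPT$ denotes the minimum cost.

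For Steiner forest, Agrawal, Klein, and Ravi~\cite{AKR} and Goemans and Williamson~\cite{GW} obtained the factor $2$ by growing moats. It stood until Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi~\cite{SF} achieved $2-10^{-11}$, which Gupta and Traub~\cite{GT} improved to $1.994$. Very recently, Alimi, Byrka, and {\L}ukasiewicz~\cite{ABL} and Lu and An~\cite{LA} showed that the bidirected cut relaxation has integrality gap below $2$; the better of their bounds is $2-1/115000$. Much smaller factors are known for trees. Steiner tree admits $\ln4+\eps$~\cite{BGRS}, with a further improvement in~\cite{HH}, and prize-collecting Steiner tree admits a factor below $1.8$~\cite{PCST}.

Approximation algorithms for prize-collecting problems began with the threshold rounding of Bienstock, Goemans, Simchi-Levi, and Williamson~\cite{BGSW}. For PCSF, Hajiaghayi and Jain~\cite{HJ} gave a primal-dual $3$-approximation and, with a random threshold, a $2.54$-approximation. K\"onemann et al.~\cite{KOPRSV} proved that the natural relaxation has integrality gap at least $9/4$. Ahmadi et al.~\cite{PCSF} nevertheless obtained the factor $2$ by a recursive algorithm, and later extended it to submodular penalties~\cite{SUB}. To our knowledge, no factor below $2$ was known for PCSF. We improve the best factors for both forest problems.

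\begin{theorem}\label{thm:pcsf}
PCSF has a randomized algorithm that runs in expected polynomial time and returns a solution of expected cost at most $1.97\cdot\OPT$.
\end{theorem}

\begin{theorem}\label{thm:sf}
Steiner forest has a randomized algorithm that runs in expected polynomial time and returns a solution of expected cost at most $1.721\cdot\OPT$.
\end{theorem}

Unlike the algorithm of~\cite{PCSF}, ours use randomness. They also enumerate terminal sets of a very large constant size, so the exponent of the running time is large. We do not obtain the same factor for the two problems. Section~\ref{sec:small} shows that the factor for PCSF tends to $1.721$ as the share of penalties in the optimum tends to zero, and identifies the step that loses in general.

\subsection{Algorithm and Techniques}

\paragraph{Steiner forest.}
Moat growing pays $2$ per unit of growth. A unit of growth uses up $d$ units of an optimal forest $F$, where $d$ is the number of edges of $F$ that the moat cuts. Only moats with $d=1$ are therefore expensive. However, the single edge of such a moat can be deleted from $F$ once the pairs that the moat separates are dealt with. This distinction between single-edge and multi-edge sets is the central idea of~\cite{PCSF}.

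We use three known ways of doing better than moat growing. One can buy small Steiner trees that merge moats early, as in Zelikovsky's relative greedy algorithm~\cite{Zel} and its adaptation to forests in~\cite{GT}. One can serve small groups of demands directly, as with the autarkic pairs of~\cite{SF} and the triples of~\cite{GT}. And one can let moats grow after their demands are met~\cite{GKPR,SF,GT,ABL}.

What is new is how these are combined. We work in rounds, each confined to times whose ratio is bounded by a constant. Within a round, every relevant group of terminals either has constant size, so that it can be solved exactly, or is so large that one extra moat for it costs almost nothing. Each round then chooses at random between two moves. The \emph{grow move} grows the moats after buying some Steiner trees. It does well except on single-edge moats of small trees of $F$. The \emph{buy move} serves small groups directly. It gains on exactly those moats and loses on multi-edge moats, where the grow move has a surplus. We show that the expected cost of a round is at most $1.721$ times the expected decrease in the cost of $F$. Since this holds for every $F$, the algorithm never has to find out which move was the right one.

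\paragraph{Penalties.}
The same algorithm works with penalties, except that it may grow moats for pairs that the optimum does not connect. It records in a vector $\xi$ how much it grew for each pair, and its additional cost is about $2\xi(Q^*)$, where $Q^*$ is the set of pairs paid for by the optimum.

\paragraph{A 1.97-approximation for PCSF.}
We maintain a guess $z\in[0,1]^D$ for the indicator vector of $Q^*$ and pay for all pairs whose $z$-value reaches a random threshold $\theta$. For small $\theta$ we serve the other pairs by the algorithm above, and for large $\theta$ by ordinary moat growing. The expected cost is at most $1.969\cdot\OPT$ plus an error that is linear in $\one_{Q^*}-z$, with coefficients that we can compute. Online gradient ascent~\cite{Zin} drives the average error to zero. As in the round-or-cut method~\cite{CFLP}, a failed rounding tells us how to change $z$. Since $z$ need not be optimal for the natural relaxation, the gap of $9/4$ does not apply.

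\subsection{Preliminaries}

A vertex set $S$ \emph{separates} a pair if it contains exactly one of its ends. It \emph{cuts} the edges in $\delta(S)$, which are those with exactly one end in $S$. For a vector $w$ and a set $X$ we write $w(X)=\sum_{i\in X}w_i$. Let $\dist(i)$ be the distance between the ends of pair $i$. We assume it is finite, since otherwise every solution pays for $i$.

Our algorithms reduce edge costs and contract edges. Edges are contracted one at a time, loops are deleted, and an edge of cost zero is contracted at once. The vertices of the current graph are called \emph{components}, and we identify them with vertex sets. A pair is \emph{settled} if it has been paid for or its ends lie in one component, and \emph{pending} otherwise. A component is \emph{separating} if it separates a pending pair. There are three operations, each with a \emph{charge}.
\begin{itemize}
\item \emph{Pay} for a pair. The charge is its penalty.
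\item \emph{Buy} an edge and contract it. The charge is its current cost.
\item \emph{Grow} a family of \emph{active} components, which must include all separating components. Each active component reduces the cost of every edge it cuts at rate $1$. The charge is $2$ per active component per unit of time.
\end{itemize}
In \emph{ordinary growth}, only the separating components are active. The argument of~\cite{GW} applies to any sequence of these operations.

\begin{lemma}\label{lem:charge}
If a sequence of operations settles all pairs, then we can compute a solution whose cost is at most the total charge.
\end{lemma}
\begin{proof}
The contracted edges form a forest. Let $F'$ be the union of its paths between the ends of the pairs that were never paid for. The original cost of an edge of $F'$ is the charge for buying it, if any, plus its total reduction. At any moment of growth, the edges of $F'$ that are not yet contracted form a forest on the components. Each leaf of this forest separates a pending pair and is therefore active. Hence the degrees of the active components sum to at most twice their number. So the cost of $F'$ is reduced no faster than growth is charged.
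\end{proof}

\section{The Base Algorithm}\label{sec:base}

This section proves the following theorem, from which both main results follow.

\begin{theorem}\label{thm:base}
There is a randomized algorithm \Base\ for PCSF that runs in expected polynomial time and returns a solution and a vector $\xi$ with $0\le\xi_i\le(|V|+|D|)\dist(i)$. For every solution $(F^*,Q)$,
\[
\E[\cost]\le1.721\,c(F^*)+1.39\,\pi(Q)+2.001\,\E[\xi(Q)]
\qquad\text{and}\qquad
\E[\xi(D\setminus Q)]\le c(F^*).
\]
\end{theorem}

We use the constants $\rho=1.7208$, $\lambda=0.3874$, $\mu=1+\lambda$, and $\tau=0.7$. They satisfy $(\rho-1)\mu\ge1$ and $\mu+\rho\lambda/2\le\rho$. These two inequalities can also be written as
\begin{equation}\label{eq:const}
2-\rho\lambda\le\rho-\lambda,\qquad 2+\rho\lambda\le2(\rho-\lambda).
\end{equation}
Moreover, $\rho-\lambda\ge\rho-\tau\ge1$, $\rho\lambda\le1$, and $e^{-\tau}\le1/2$. Let $\eps$ be a small constant with $1/\eps$ an integer, and put $\Gamma=\eps^{-2/\eps^3}$ and $k=\Gamma/\eps$. Constants hidden by $O(\cdot)$ do not depend on $\eps$.

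\subsection{One Round}

The algorithm repeats the following round until no pair is pending.

\paragraph{Choosing a scale.}
Set the clock to $0$ and simulate ordinary growth. Let $N(t)$ be the number of active components after all contractions at time $t$, and let $M(t)=\int_0^tN$. The function $N$ is nonincreasing and eventually zero. Define
\[
t_1=\min\{t>0:\ tN(t)\le\eps^3M(t)\},\qquad t_0=t_1/\Gamma,\qquad M=M(t_1).
\]
The quantity $tN(t)-\eps^3M(t)$ is positive for small $t>0$ and does not decrease between contractions, so a contraction occurs at $t_1$. Before $t_1$ we have $(\ln M(t))'\ge\eps^3/t$. Integrating from $t_0$ to $t_1$ gives
\begin{equation}\label{eq:scale}
t_0N(t_0)\le M(t_0)\le\Gamma^{-\eps^3}M=\eps^2M,
\qquad\text{and hence}\qquad N(t_0)/k\le\eps^3M/t_1 .
\end{equation}
We actually perform this growth up to time $t_0$. For the rest of the round, vertices, costs, and pairs refer to the graph and the pending pairs at time $t_0$. The $N(t_0)$ vertices that are ends of these pairs are the \emph{terminals}. A vertex set is \emph{heavy} if it has more than $k$ terminals, and \emph{light} otherwise.

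\paragraph{Prices.}
Let $W$ be a set of terminals and $P$ a set of pairs, each with an end in $W$. We can settle $P$ by partitioning $W$, buying a minimum Steiner tree for each class, and paying for the pairs of $P$ whose ends are not in a common class. Let $\price(W,P)$ be the least total cost of doing so. For $|W|\le k^2$ it can be computed in polynomial time~\cite{DW}. If $S$ is light and separates no pair, $\price(S)$ denotes this value for the terminals and pairs inside $S$.

\paragraph{The trial.}
Starting at $t_0$, we simulate a process called the \emph{trial}. Until $t_1$ it is ordinary growth. From $t_1$ on, a component $S$ is active if it is separating, if it is heavy, or if it is neither and
\begin{equation}\label{eq:extend}
2m(S)<\mu\cdot\price(S).
\end{equation}
Here $m(S)$ is the total active time, since $t_0$, of all components contained in $S$, including $S$ itself. The trial stops at a time $t_2\in[t_1,t_1+t_1/\eps^2]$ chosen below.

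Cut the time axis at $t_1$ and whenever a component or its activity changes. A \emph{moat} is an active component $S$ together with one of the resulting intervals, whose length we denote by $y_S$. We treat moats as vertex sets. They form a laminar family, and $\sum_{S:e\in\delta(S)}y_S\le c_e$ for every edge $e$. Moats in $[t_0,t_1]$ are \emph{early}, and the others are \emph{late}.

An early moat $S$ is \emph{bad at time} $t\ge t_1$ if the component containing $S$ is active at $t$, but the components containing $S$ were active for less than $t_1/\eps$ in total during $[t_1,t]$. The times at which $S$ is bad have measure at most $t_1/\eps$. By averaging, we can choose $t_2$ so that the moats that are bad at $t_2$ have total $y$-value at most $\eps M$.

\begin{definition}
A moat is \emph{negligible} if it is bad at $t_2$, if it is heavy, or if it is late and separating.
\end{definition}

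\begin{lemma}\label{lem:negligible}
The negligible moats have total $y$-value at most $4\eps M$.
\end{lemma}
\begin{proof}
Bad moats contribute at most $\eps M$. Heavy moats contribute at most $t_2N(t_0)/k\le2\eps M$ by~\eqref{eq:scale}. The number of separating components never increases, so late separating moats contribute at most $N(t_1)t_1/\eps^2\le\eps M$.
\end{proof}

The components of the trial at time $t_2$ are \emph{final}. A final component is \emph{open} if it is active at $t_2$, and \emph{finished} otherwise. A finished component is light, separates no pair, and violates~\eqref{eq:extend}. Let $\cA$ be the set of early moats inside open components.

A pair is \emph{short} if its ends lie in the same final component. An early moat is \emph{short} if all pairs it separates are short. For each early moat $S$ choose a pair $p(S)$ that it separates, taking a pair that is not short whenever there is one. Let $w_i$ be the total $y$-value of the early moats with $p(S)=i$. By~\eqref{eq:scale}, $w(D)\ge(1-\eps^2)M$.

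\paragraph{Two covering programs.}
We solve two linear programs of the form
\[
\min\Big\{\sum_Wa_Wx_W-\gamma\sum_{S\in\cA}y_Sh_S\ :\quad h_S\le\sum_{W\text{ covers }S}x_W\ \ \forall S\in\cA,\quad 0\le x,h\le1\Big\},
\]
where $W$ ranges over the nonempty sets of at most $k^2$ terminals.
\begin{itemize}
\item In the \emph{tree program}, $\gamma=1/\tau$, and $a_W$ is $2t_1$ plus the cost of a minimum Steiner tree for $W$. Here $W$ covers $S$ if $W\cap S\ne\emptyset$. Call the optimal value $\Vt$.
\item In the \emph{settling program}, $\gamma=\rho$ and $a_W=\price(W,P_W)$, where $P_W$ is the set of short pairs with an end in $W$. Here $W$ covers $S$ if every pair that $S$ separates is in $P_W$. Call the optimal value $\Vs$.
\end{itemize}

\paragraph{The two moves.}
The round ends with one of the two moves in Algorithm~\ref{alg:base}. All random choices are independent. When purchases overlap, we skip edges that have become loops and pairs that are already settled.

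\begin{algorithm}[ht]
\caption{\Base}\label{alg:base}
\begin{algorithmic}[1]
\State $\xi\gets0$
\While{some pair is pending}
\State Choose the scale and perform ordinary growth until $t_0$.
\State Simulate the trial and solve the two programs.
\State With probability $q=\eps/(1+\eps)$ make the grow move, and otherwise the buy move.
\EndWhile
\State \Return the solution given by Lemma~\ref{lem:charge}, and $\xi$.
\Statex \textbf{Buy move} (with $x$ optimal for the settling program)
\State For each $W$, with probability $\eps\lambda x_W$, settle $P_W$ at its price.
\Statex \textbf{Grow move} (with $x$ optimal for the tree program)
\State For each $W$, with probability $\tau x_W$, buy a minimum Steiner tree for $W$.\label{line:trees}
\State For each finished $S$, with probability $1/2$, settle its pairs at $\price(S)$ and \emph{discard} $S$.
\State Call a moat \emph{kept} if it is not inside a discarded component.
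\State Grow from $t_0$ to $t_2$, activating the components that contain a kept moat of the current time.\label{line:replay}
\State $\xi\gets\xi+w$
\end{algorithmic}
\end{algorithm}

The next lemma is a version of the timed contraction argument of~\cite{GT}.

\begin{lemma}\label{lem:replay}
In Line~\ref{line:replay}, all separating components are active. Afterwards, each final component that was not discarded lies inside one actual component, all short pairs are settled, and each remaining edge $e$ has been reduced by at least the total $y$-value of the kept moats that cut $e$. The expected charge of the grow move is at most
\[
\tau\Vt+2y(\text{moats in open components})+\rho\,y(\text{moats in finished components}).
\]
\end{lemma}
\begin{proof}
We claim that at all times, each trial component outside the discarded sets lies inside an actual component. As long as this holds, an edge between two actual components is reduced at least as fast as the kept moats reduce it in the trial. An edge that the trial contracts outside the discarded sets is cut only by kept moats, so its ends actually merge no later than in the trial. The claim follows by induction over the events. The discarded sets contain no ends of pairs that are still pending. Thus an actual separating component contains a kept separating moat and is active. The remaining structural statements follow as well.

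At a time before $t_1$, each active component contains either a tree bought in Line~\ref{line:trees} or a kept moat that no bought set covers. Components of the first kind are charged at most $2t_1$ per tree, which is included in $a_W$. A moat $S\in\cA$ is covered with probability at least $1-e^{-\tau h_S}\ge h_S/2$, which saves $y_Sh_S$ in expectation. The trees and these savings together contribute at most $\tau\Vt$. Apart from them, each kept moat is charged at most $2y_S$. A finished component $S$ therefore contributes at most
\[
\tfrac12\price(S)+\tfrac12\cdot2m(S)\le(1/\mu+1)\,m(S)\le\rho\,m(S).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:time}
\Base\ runs in expected polynomial time, and $\xi_i\le(|V|+|D|)\dist(i)$.
\end{lemma}
\begin{proof}
Consider the final component in which the trial contracts an edge at $t_1$. A grow move either contracts this component or discards it and settles a pair. So there are at most $|V|+|D|$ grow moves and, in expectation, at most $(|V|+|D|)/q$ rounds. A round has $O(|V|)$ growth events and solves two programs of polynomial size. Event times and costs arise by additions and by multiplications with rational constants, so their encoding lengths stay polynomial. Finally, each moat separating $i$ cuts a shortest path between its ends, so $w_i\le\dist(i)$ in every round.
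\end{proof}

\subsection{Analysis}

Fix a solution $(F^*,Q)$. We maintain an inclusion-minimal forest $F\subseteq F^*$ in the current graph that connects all pending pairs outside $Q$. After the growth to $t_0$, and after each move, we replace $F$ by a minimal such subset of the union of the old paths of the pairs outside $Q$ that are still pending. With $c$ denoting current costs, our potential is
\[
\Phi=\rho\,c(F)+\mu\,\pi(\text{pending pairs of }Q).
\]
Neither term ever increases.

Now consider one round, and let $F$ be the forest at time $t_0$. Put $d(S)=|F\cap\delta(S)|$. If $S$ is early and $p(S)\notin Q$, then $d(S)\ge1$. We also use the following consequence of minimality.
\begin{quote}
$(\ast)$ If $e$ is the only edge that $S$ cuts in some tree of $F$, then $e$ is on the path of a pair outside $Q$, and $S$ separates every such pair.
\end{quote}
In particular, a set that separates no pair has $d(S)\ne1$.

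\begin{definition}[Classes of moats and edges]
Let $\cZ$ consist of the inclusion-maximal sets among the late, light, nonseparating moats with $d(S)=0$. A moat is \emph{enclosed} if it is contained in a member of $\cZ$, and \emph{regular} if it is neither enclosed nor negligible. A tree of $F$ is \emph{small} if it has at most $k$ terminals and lies inside one final component. We partition $F$ as follows.
\begin{itemize}
\item $F_0$ contains the edges inside members of $\cZ$.
\item $F_1$ contains the other edges of small trees in open components.
\item $F_2$ contains the other edges with both ends in the same open component.
\item $F_3$ contains all remaining edges.
\end{itemize}
Let $Q_0$ be the set of pairs of $Q$ inside members of $\cZ$, and $Q_1$ the set of all other short pairs of $Q$. Finally, we define three subsets of $\cA$.
\begin{itemize}
\item $\cA_1$ contains the regular short moats that have $d(S)=0$, or have $d(S)=1$ and cut $F_1$.
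\item $\cA_2$ contains the regular moats that separate a pair outside $Q$ whose tree is not small.
\item $\cB$ contains the short moats with $d(S)\ne1$.
\end{itemize}
\end{definition}

By laminarity, regular moats do not cut $F_0$, and enclosed moats cut no other edges of $F$. A regular late moat has $d(S)\ge2$.

Let $X_{\rm grow}$ and $X_{\rm buy}$ be the expected charge of the respective move minus the expected decrease of $\Phi$ that it causes. Let $\Delta$ be the expected decrease of $c(F)$ in the grow move. We first estimate the effects of the two moves, then bound the values of the two programs, and finally add the bounds in Lemma~\ref{lem:round}.

\begin{lemma}\label{lem:grow}
The grow move settles $Q_0\cup Q_1$ and removes $F_0\cup F_1\cup F_2$ from $F$. Put $\phi_S=1$ if $S$ lies in an open component or $d(S)=1$, and $\phi_S=1/2$ otherwise. Then every edge $e\in F$ contributes at least $\sum_{S:e\in\delta(S)}\phi_Sy_S$ to $\Delta$. In particular,
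\[
w(D\setminus Q)\le\Delta\qquad\text{and}\qquad\sum_Sd(S)y_S\le2\Delta .
\]
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:replay}. All short pairs are settled. The edges of $F_0$ serve only short pairs, and those of $F_1\cup F_2$ are contracted or become loops. If $e$ is the only edge of $F$ cut by some moat in a finished component, then $e$ serves only short pairs by $(\ast)$, so it is removed and contributes all of $c_e$. For any other edge, note that moats in open components are always kept and the others are kept with probability $1/2$. The two inequalities follow because $\phi_S\ge1/2$, and $\phi_Sd(S)\ge1$ whenever $d(S)\ge1$.
\end{proof}

\begin{lemma}\label{lem:buy}
$X_{\rm buy}/\eps\le\lambda\Vs+\rho\lambda\,y(\cB)+O(\eps)M$.
\end{lemma}
\begin{proof}
The expected charge is at most $\eps\lambda\sum_Wa_Wx_W$. A moat $S\in\cA$ is covered by a chosen set with probability at least $1-e^{-\eps\lambda h_S}\ge(1-\eps)\eps\lambda h_S$. If $S$ is covered and $d(S)=1$, its edge leaves $F$ by $(\ast)$. So $c(F)$ decreases by at least the total $y$-value of the covered moats with $d(S)=1$. Therefore
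\[
X_{\rm buy}/\eps\le\lambda\sum_Wa_Wx_W-(1-\eps)\rho\lambda\sum_{d(S)=1}y_Sh_S
\le\lambda\Vs+\rho\lambda\sum_{d(S)\ne1}y_Sh_S+O(\eps)M .
\]
Only short moats can have $h_S>0$, so the last sum is at most $y(\cB)$.
\end{proof}

\begin{lemma}\label{lem:tree}
$\tau\Vt\le\tau\,c(F_2)-y(\cA_2)+O(\eps)(M+\Delta)$.
\end{lemma}
\begin{proof}
Each moat of $\cA_2$ contains a terminal on a tree that is not small. Mark one such terminal for each moat. A \emph{piece} is a connected component of the graph with edge set $F_2$ that contains a marked terminal; it may be a single vertex.

A piece with $r>k$ terminals can be split into at most $2r/k$ edge-disjoint subtrees, with each terminal assigned to a subtree containing it and at most $2k$ terminals assigned to each. To see this, root the piece and take a lowest vertex $v$ with at least $k$ unassigned terminals at or below it. Collect $v$ and its child branches one at a time until they hold at least $k$ unassigned terminals, assign these, detach the collected branches, and repeat. What remains at the end forms one more subtree. By~\eqref{eq:scale}, all such pieces together give at most $2\eps^3M/t_1$ subtrees.

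We do not split a piece with at most $k$ terminals. Since its tree is not small, some edge of $F$ leaves it and also leaves its final component. The piece has a terminal in a moat $S\in\cA_2$. As $S$ lies in an open component and is not bad, the late moats containing $S$ have total $y$-value at least $t_1/\eps$. Each of them cuts an edge of the piece or that leaving edge. An edge is counted for at most two pieces, so by Lemma~\ref{lem:grow} there are at most $4\eps\Delta/t_1$ pieces of this kind.

Set $x_W=1$ for the terminal sets of all these subtrees and unsplit pieces. They cover $\cA_2$, and their $a_W$-values sum to at most $c(F_2)+4\eps^3M+8\eps\Delta$.
\end{proof}

\begin{lemma}\label{lem:settle}
$\Vs\le c(F_1)+2\pi(Q_1)-\rho\,y(\cA_1)$.
\end{lemma}
\begin{proof}
For a tree $T$ of $F_1$, the \emph{moats of $T$} are the light moats with $d(S)=1$ that cut $T$. Let $X_T$ be the union of these moats and the vertex set of $T$. By $(\ast)$, each moat of $T$ contains a terminal of $T$, so $X_T$ has at most $k^2$ terminals. Consider the family of all sets $X_T$ and all light moats with $d(S)=0$ in open components. No edge of $F$ leaves any of its members.

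This family is laminar. Indeed, let $S$ be a moat with $d(S)=0$ or a moat of a tree other than $T$, and suppose that $S$ meets $T$. Then $S$ contains $T$. Each moat of $T$ meets $S$ and cannot contain $S$, so $X_T\subseteq S$. It remains to consider two members that meet within moats of both. These moats are nested. The smaller one is either itself a member, and we are done, or a moat of some tree, in which case the larger one meets that tree and the previous argument applies.

Take the maximal members and delete from them all vertices in $\bigcup\cZ$. The resulting sets are disjoint, no edge of $F$ leaves them, and the edges of $F$ inside them belong to $F_1$. Let $X$ be one of them and $W$ its terminal set. Partitioning $W$ by the trees of $F$ gives
\[
\price(W,P_W)\le c(\text{edges of $F$ inside }X)+\pi(Q\cap P_W).
\]
Members of $\cZ$ separate no pair, so $Q\cap P_W\subseteq Q_1$. Each pair belongs to at most two of the sets $P_W$, so the prices sum to at most $c(F_1)+2\pi(Q_1)$. Finally, a moat $S\in\cA_1$ lies inside a maximal member, and the pairs it separates have no end in $\bigcup\cZ$. Hence one of the sets $W$ covers $S$. Setting $x_W=1$ for all of them proves the bound.
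\end{proof}

\begin{lemma}\label{lem:round}
$X_{\rm grow}+X_{\rm buy}/\eps\le2w(Q)+O(\eps)(M+\Delta)$.
\end{lemma}
\begin{proof}
Put $u_S=\rho$ for moats in finished components, and
\[
u_S=2-\one[S\in\cA_2]-\rho\lambda\,\one[S\in\cA_1]+\rho\lambda\,\one[S\in\cB]
\]
for moats in open components. Note that $u_S\le3$. Add the bounds of Lemmas~\ref{lem:replay} and~\ref{lem:grow}--\ref{lem:settle}. The term $\pi(Q_1)$ gets the coefficient $2\lambda-\mu\le0$ and can be dropped. It remains to show that, up to $O(\eps)M$, the sum $\sum_Su_Sy_S$ is at most
\begin{equation}\label{eq:income}
\rho\,c(F_0)+\mu\,\pi(Q_0)+(\rho-\lambda)c(F_1)+(\rho-\tau)c(F_2)
+\rho\sum_{e\in F_3}\sum_{S:e\in\delta(S)}\phi_Sy_S+2w(Q).
\end{equation}
By Lemma~\ref{lem:negligible} we may ignore negligible moats. We distribute the last term of~\eqref{eq:income} by giving $2y_S$ to each early moat with $p(S)\in Q$.

\emph{Enclosed moats.} A set $Z\in\cZ$ grows only while~\eqref{eq:extend} holds. Since $d(Z)=0$, its price is at most the cost of $F$ inside $Z$ plus the penalties of $Q$ inside $Z$. Hence
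\[
2y(\text{enclosed moats})\le\mu\big(c(F_0)+\pi(Q_0)\big).
\]
This pays for $u_S$, except for the additional $\rho\lambda$ when $S\in\cB$. If such a moat has $d(S)=0$, then $p(S)\in Q$, and its part of $2w(Q)$ suffices. The enclosed moats with $d(S)\ge2$ have total $y$-value at most $c(F_0)/2$. Since $\mu+\rho\lambda/2\le\rho$, the first two terms of~\eqref{eq:income} are enough.

\emph{Regular moats.} We distribute the other terms of~\eqref{eq:income}. Per unit of $y_S$, a moat receives $\rho-\lambda$ for each edge of $F_1$ that it cuts, $\rho-\tau$ for each edge of $F_2$, and $\rho\phi_S$ for each edge of $F_3$. We check that its total income per unit is at least $u_S$.

Suppose that $S$ lies in a finished component. Then it cuts only edges of $F_3$. It receives at least $\rho$ if $d(S)\ge1$. If $d(S)=0$, it is early with $p(S)\in Q$ and receives $2\ge\rho$.

Suppose that $S$ lies in an open component. Then it receives at least $1$ for every edge of $F$ that it cuts, and there are four cases.
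\begin{enumerate}
\item $S$ is late. Then $u_S=2\le d(S)$.
\item $S$ is early and $p(S)\in Q$. Then it receives at least $2+d(S)$. If $d(S)=0$, then $u_S\le2$, because $S\in\cB$ implies $S\in\cA_1$. Otherwise $u_S\le3$ suffices.
\item $S\in\cA_2$. Then $d(S)\ge1$. We have $u_S\le1$ if $d(S)=1$, and $u_S\le2$ otherwise.
\item $S$ is early, $p(S)\notin Q$, and $S\notin\cA_2$. Then the tree of $p(S)$ is small, so $S$ cuts $F_1$ and $p(S)$ is short. By the choice of $p(S)$, the moat $S$ is short. If $d(S)=1$, then $S\in\cA_1$, and $u_S=2-\rho\lambda\le\rho-\lambda$ by~\eqref{eq:const}. If $d(S)=2$, the second edge is also in $F_1$, since otherwise $(\ast)$ would put $S$ in $\cA_2$. Then $u_S=2+\rho\lambda\le2(\rho-\lambda)$ by~\eqref{eq:const}. If $d(S)\ge3$, then $u_S\le3$ suffices.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Condition on the state at the start of a round. The growth up to $t_0$ is charged at most $2\eps^2M=q\cdot O(\eps)M$. The two moves have probabilities $q$ and $1-q=q/\eps$. Also $M\le2w(D)\le2w(Q)+2\Delta$ by Lemma~\ref{lem:grow}. So Lemma~\ref{lem:round} gives, for the whole round,
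\[
\E[\text{charge}]\le\E[\text{decrease of }\Phi]+(2+O(\eps))\,q\,w(Q)+O(\eps)\,q\Delta .
\]
Here $qw$ is the expected increase of $\xi$, and $q\Delta$ is at most the expected decrease of $c(F)$. All terms are nonnegative, so we can sum over the rounds. By Lemma~\ref{lem:charge},
\[
\E[\cost]\le(\rho+O(\eps))\,c(F^*)+\mu\,\pi(Q)+(2+O(\eps))\,\E[\xi(Q)].
\]
For small enough $\eps$ this is the first inequality of the theorem. Summing $q\,w(D\setminus Q)\le q\Delta$ gives the second. Lemma~\ref{lem:time} supplies the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sf}]
Run \Base\ with $\pi_i=\dist(i)$, and connect each paid pair by a shortest path. Apply Theorem~\ref{thm:base} to an optimal Steiner forest with $Q=\emptyset$.
\end{proof}

\section{The Iterative Algorithm}\label{sec:iter}

We now deal with the term $\xi(Q)$. We begin with two reductions that bound the numbers in the input. First, replace each $\pi_i$ by $\min(\pi_i,\dist(i))$. This does not change the problem, because a pair can always be connected by a shortest path. With $U=\max_i\pi_i$ we then have $U\le\OPT\le|D|U$, and we may assume $U>0$. Second, pay for and delete every pair with $\dist(i)>|D|U$, since every optimal solution pays for it. Let $(F^*,Q^*)$ be an optimal solution of the remaining instance with $F^*$ inclusion-minimal, and let $z^*$ be the indicator vector of $Q^*$.

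Put $\alpha=1.969$ and $\beta=1.39$. We draw thresholds from $(0,1/\alpha)$ according to the continuous distribution function
\[
H(\theta)=
\begin{cases}
\alpha\theta\,\dfrac{1-\beta/10}{1-\beta\theta}&\text{if }0\le\theta\le0.1,\\[2mm]
\min(\alpha\theta,1)&\text{if }0.1\le\theta\le1 .
\end{cases}
\]
Let $b(s)=\alpha-\beta\Pr[s<\theta\le0.1]$. The function $H$ is chosen so that
\begin{equation}\label{eq:H}
H(s)\le b(s)\,s\qquad\text{for all }s\in[0,1].
\end{equation}
For $s\ge0.1$ this is immediate. For $s\le0.1$ we have $b(s)=\alpha(1-\beta/10)+\beta H(s)$, and equality holds.

Algorithm~\ref{alg:iter} gives the procedure. The step size $\eta$ and the number $R$ of iterations are fixed in the proof of Theorem~\ref{thm:pcsf}.

\begin{algorithm}[ht]
\caption{Iterative algorithm for PCSF}\label{alg:iter}
\begin{algorithmic}[1]
\State $z\gets0$
\For{$R$ iterations, each starting from the input graph}
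\State Draw $\theta$ from $H$. Let $D_\theta=\{i:z_i<\theta\}$, and pay for all other pairs.
\If{$\theta\le0.1$}
\State Run \Base\ on $D_\theta$, and put $v_i=2.001\,\xi_i/(1-z_i)$ for $i\in D_\theta$.
\Else
\State Connect $D_\theta$ by ordinary growth.
\State Assign each moat to a pair of least $z$-value among the pairs of $D_\theta$ it separates.
\State Let $\xi_i$ be the growth assigned to $i$, and put $v_i=2\xi_i/(1-z_i)$ for $i\in D_\theta$.
\EndIf
\State Record the solution. Put $v_i=0$ for $i\notin D_\theta$, and $g_i=v_i-b(z_i)\pi_i$ for all $i$.
\State Replace each $z_i$ by the point of $[0,1]$ closest to $z_i+\eta g_i$.
\EndFor
\State \Return the cheapest recorded solution.
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

Fix $z$ and consider one iteration. The \emph{level} $\ell_e$ of an edge $e\in F^*$ is the least $z_i$ among the pairs $i\notin Q^*$ whose path uses $e$. The forest $F_\theta=\{e\in F^*:\ell_e<\theta\}$ connects all pairs of $D_\theta\setminus Q^*$. Let $C_\theta$ be the cost of the solution that the iteration finds for $D_\theta$. We bound it in the two branches and then average over $\theta$.

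\begin{lemma}\label{lem:low}
Let $r(\theta)=1.721+2.001\,\theta/(1-\theta)$. If \Base\ is run on $D_\theta$, then, conditionally on $\theta$,
\[
\E[C_\theta]\le r(\theta)\,c(F_\theta)+\beta\,\pi(Q^*\cap D_\theta)+\E\langle v,z^*-z\rangle .
\]
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:base} to the solution $(F_\theta,Q^*\cap D_\theta)$. For $i\in D_\theta$,
\[
z_i^*=\frac{z_i}{1-z_i}(1-z_i^*)+\frac{z_i^*-z_i}{1-z_i}
\le\frac{\theta}{1-\theta}(1-z_i^*)+\frac{z_i^*-z_i}{1-z_i}.
\]
Multiply by $2.001\,\xi_i$, sum over $i$, and use $\E[\xi(D_\theta\setminus Q^*)]\le c(F_\theta)$.
\end{proof}

\begin{lemma}\label{lem:high}
If ordinary growth is run on $D_\theta$, then
\[
C_\theta\le\sum_{e\in F_\theta}c_e\max\Big(\frac2{1-\ell_e},\frac1{1-\theta}\Big)+\langle v,z^*-z\rangle .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:charge},
\[
C_\theta\le2\xi(D_\theta)=\sum_{i\in D_\theta\setminus Q^*}\frac{2\xi_i}{1-z_i}+\langle v,z^*-z\rangle .
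\]
A moat $S$ assigned to a pair $i\notin Q^*$ cuts $F_\theta$. Spread its contribution $2y_S/(1-z_i)$ evenly over the edges of $F_\theta$ that it cuts. If there are at least two, each gets at most $y_S/(1-\theta)$. If there is only one, say $e$, then $S$ separates the pair that defines $\ell_e$. Thus $z_i\le\ell_e$, and $e$ gets at most $2y_S/(1-\ell_e)$. The moats cutting an edge $e$ have total $y$-value at most $c_e$, which proves the bound.
\end{proof}

\begin{lemma}\label{lem:iteration}
The solution recorded in an iteration has expected cost at most
\[
\alpha\big(c(F^*)+\pi(Q^*)\big)+\E\langle g,z^*-z\rangle .
\]
\end{lemma}
\begin{proof}
We first account for penalties. A pair $i$ lies outside $D_\theta$ with probability $H(z_i)$. By~\eqref{eq:H},
\[
H(z_i)\pi_i\le b(z_i)\pi_iz_i^*-b(z_i)\pi_i(z_i^*-z_i).
\]
The last term combines with $\langle v,z^*-z\rangle$ to give $\langle g,z^*-z\rangle$. Averaging Lemma~\ref{lem:low} over $\theta$ adds $\beta\Pr[z_i<\theta\le0.1]\,\pi_iz_i^*$. The coefficient of $\pi_iz_i^*$ is therefore exactly $\alpha$.

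Next consider an edge of level $\ell$. It contributes only when $\theta>\ell$, so assume $\ell<1/\alpha$. We always have $1/(1-\theta)<2.032$, and $1/(1-\theta)>2$ holds with probability $1-\alpha/2=0.0155$. Replacing the maximum in Lemma~\ref{lem:high} by $2/(1-\ell)$ thus changes its expectation by less than $0.0005$. For $\ell\ge0.1$, the coefficient of $c_e$ is at most
\[
\frac{2(1-\alpha\ell)}{1-\ell}+0.0005\le\frac{2\cdot0.8031}{0.9}+0.0005<\alpha .
\]
For $\ell\le0.1$ it is at most
\[
f(\ell)=\int_\ell^{0.1}r(\theta)H'(\theta)\,d\theta+\frac{2\cdot0.8031}{1-\ell}+0.0005 .
\]
On $[0,0.1]$ we have $H'\ge\alpha(1-\beta/10)>1.695$. Hence $f'\le-1.721\cdot1.695+1.6062/0.81<0$, and it suffices to bound $f(0)$. On the same interval,
\[
H(\theta)\,r'(\theta)\ge1.695\,\theta(1+1.39\,\theta)\cdot2.001(1+2\theta)\ge3.39\,\theta(1+3.39\,\theta).
\]
The right-hand side has integral greater than $0.0207$ over $[0,0.1]$. Also $r(0.1)H(0.1)<0.3827$. Integration by parts now gives
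\[
f(0)\le0.3827-0.0207+1.6062+0.0005=1.9687<\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcsf}]
Let $\sigma=10^{-4}U$. To keep the encoding of $z$ short, we round each $g_i$ toward zero to a multiple of $\sigma/|D|$ before the update. This adds at most $\sigma$ to the bound of Lemma~\ref{lem:iteration}. In both branches $\xi_i\le(|V|+|D|)\dist(i)$, and $1/(1-z_i)<2.032$ for $i\in D_\theta$. By the initial reductions, we therefore know a bound $L\ge\|g\|_2$ with $L/U$ polynomial in the input size. Choose $\eta=\sigma/L^2$ and $R=\lceil|D|L^2/\sigma^2\rceil$. Then $R$ is polynomial, and so is the expected running time.

We apply the standard regret argument~\cite{Zin}. Projection onto $[0,1]^D$ does not increase the distance to $z^*$, so the updated vector $z'$ satisfies
\[
\|z'-z^*\|_2^2\le\|z-z^*\|_2^2-2\eta\langle g,z^*-z\rangle+\eta^2L^2 .
\]
Summing over the iterations shows that, for every outcome, the average of $\langle g,z^*-z\rangle$ is at most $|D|/(2\eta R)+\eta L^2/2\le\sigma$. By Lemma~\ref{lem:iteration}, the average recorded solution, and hence the cheapest one, has expected cost at most $\alpha(c(F^*)+\pi(Q^*))+2\sigma$. Adding the penalties paid in the initial reduction and using $U\le\OPT$ gives expected cost at most $1.9692\cdot\OPT$.
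\end{proof}

\subsection{Improving the Ratio When Penalties Are Small}\label{sec:small}

If the optimum pays little in penalties, a fixed small threshold does better.

\begin{corollary}
Fix $\theta\in(0,1/2]$ and $\zeta>0$, and let $(F^*,Q^*)$ be an optimal solution. In expected polynomial time we can find a solution of expected cost at most
\[
\Big(1.721+\frac{2.001\,\theta}{1-\theta}\Big)c(F^*)+\frac{\pi(Q^*)}{\theta}+\zeta\cdot\OPT .
\]
\end{corollary}
\begin{proof}
In Algorithm~\ref{alg:iter}, always use this $\theta$ and always run \Base. Put $g_i=v_i$ for $i\in D_\theta$ and $g_i=-\pi_i/\theta$ otherwise. For $i\notin D_\theta$ we have $\pi_i\le\pi_iz_i/\theta=\pi_iz_i^*/\theta+g_i(z_i^*-z_i)$. Combine this with Lemma~\ref{lem:low} and $\beta\le1/\theta$, and repeat the proof of Theorem~\ref{thm:pcsf} with $\sigma=\zeta U/2$.
\end{proof}

The gap between our two factors comes from the term $2.001\,\theta/(1-\theta)$ in Lemma~\ref{lem:low}. It is charged to every edge of $F_\theta$, whereas Lemma~\ref{lem:high} charges single-edge moats according to the level of their edge. The proof of Lemma~\ref{lem:high} does not carry over to \Base, because a buy move can settle the pair that defines $\ell_e$ while other pairs still need $e$. Whether PCSF can be approximated as well as Steiner forest remains open.

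\end{document}
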